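\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{factI}{Theorem I}
\newtheorem*{factII}{Theorem II}
\newtheorem*{factIII}{Theorem III}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbf R}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hd}{\mathcal H^d_\infty}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[H\"older propagation of smallness]{H\"older propagation of smallness for elliptic equations with critical lower order terms}
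\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove H\"older propagation of smallness for second order elliptic equations with Lipschitz leading coefficients, a potential in $L^{n/2}$ and first order terms in $L^n$. The solution need only be small on a set of Hausdorff dimension greater than $n-1$. For the equation $\di(g\nabla u)=W\cdot\nabla u$ we prove the same estimate for the gradient, from sets of dimension greater than $n-2$; this answers a question of Logunov and Malinnikova. The Lebesgue exponents and both thresholds for the dimension are sharp.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns uniformly elliptic equations of second order in a bounded domain $\Omega\subset\R^n$, $n\ge3$. The leading part is in divergence form and has Lipschitz coefficients. The other coefficients are only assumed to lie in the Lebesgue spaces that are invariant under scaling. This is the setting of T.~Wolff's theorem on weak unique continuation \cite{W1}. Strong unique continuation holds under slightly stronger assumptions \cite{KT1}, but fails in our class when $n\ge5$, see \cite{W2}.

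\subsection{The problem and earlier results}
We ask how small a normalized solution must be on a compact subset of $\Omega$ if it is of size $\epsilon$ on a given set $E$. When $E$ is a ball and the coefficients are regular, the three sphere inequality gives the H\"older bound $C\epsilon^\gamma$, see \cite{ARRV}. For sets of positive measure and non-analytic coefficients, weaker bounds were found by N.~Nadirashvili \cite{N} and S.~Vessella \cite{V}.

For singular lower order terms, uniqueness from sets of positive measure is due to R.~Regbaoui \cite{R}, and it was made quantitative by E.~Malinnikova and S.~Vessella \cite{MV}, whose article is our starting point. For a potential in $L^{n/2}$ and first order terms in $L^s$, $s>n$, they obtained the bound $C|\log\epsilon|^{-c}$. For a potential in $L^{s/2}$ they improved it to $C\exp(-c|\log\epsilon|^\mu)$.

A.~Logunov and E.~Malinnikova \cite{LM} proved the H\"older bound for equations without lower order terms and for sets of dimension greater than $n-1$. Bounded lower order terms were added by K.~Le Balc'h and J.~Martin \cite{LBM} and by J.~Zhu, see the account in \cite{MZ}. Recently E.~Malinnikova and J.~Zhu \cite{MZ} obtained the H\"older bound for $\Delta u+Vu=0$ with complex $V\in L^t$, $t>n/2$, and sets of positive measure. For open sets $E$, the Laplacian with subcritical terms of orders zero and one is treated by P.~Caro, S.~Ervedoza and L.~Thabouti \cite{CET}; see also \cite{LBT} for Lipschitz leading coefficients and estimates near the boundary.

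For gradients, smallness is propagated in \cite{LM} from sets of dimension greater than $n-1-c_n$, where $c_n>0$ is small. Question~1 of that article asks whether any dimension greater than $n-2$ suffices. This is known in the plane \cite{F,Z}. B.~Foster and J.~Gallegos \cite{FG}, building on \cite{M}, proved it for harmonic functions in all dimensions. Their proof uses analyticity, and they leave the question open even for $C^\infty$ coefficients.

\subsection{Formulation of the results}
Let $Pu=\di(g\nabla u)$. We study weak solutions $u\in W^1_2(\Omega)$ of
\begin{equation}\label{eq}
Pu=Vu+W_1\cdot\nabla u+\di(W_2u).
\end{equation}
The matrix $g$ is real and symmetric, and for $x,y\in\Omega$, $\zeta\in\R^n$,
\begin{equation}\label{ell}
\lambda|\zeta|^2\le g(x)\zeta\cdot\zeta\le\lambda^{-1}|\zeta|^2,\qquad |g(x)-g(y)|\le\Lambda_0|x-y|.
\end{equation}
The solution and the remaining coefficients may be complex-valued, and
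\begin{equation}\label{crit}
V\in L^{n/2}(\Omega),\qquad W_1,W_2\in L^n(\Omega).
\end{equation}

As in \cite{MV}, put $\Omega(\rho)=\{x\in\Omega:\dist(x,\partial\Omega)>4\rho\}$. The size of a set is measured by the Hausdorff content
\[
\Hd(E)=\inf\Big\{\sum_j r_j^d:\ E\subset\bigcup_j B_{r_j}(x_j)\Big\}.
\]
Solutions may be unbounded. We therefore write $\sup_E|U|$ for the supremum of $|U(x)|$ over the Lebesgue points of $U$ that lie in $E$, where $U(x)$ is the limit of the averages. The proofs show that such points exist.

\begin{theorem}\label{th1}
Assume \eqref{ell} and \eqref{crit}, and let $n-1<d\le n$ and $m,\rho>0$. There exist $C$ and $\gamma\in(0,1)$ such that
\[
\|u\|_{L^2(\Omega(\rho))}\le C\big(\sup_E|u|\big)^\gamma\|u\|_{L^2(\Omega)}^{1-\gamma}
\]
for every solution of \eqref{eq} and every $E\subset\Omega(\rho)$ with $\Hd(E)\ge m$. In particular, if $E\subset\Omega(\rho)$ is measurable, $|E|\ge m$, $\|u\|_{L^2(\Omega)}\le1$ and $\|u\|_{L^2(E)}\le\epsilon$, then
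\begin{equation}\label{holder}
\|u\|_{L^2(\Omega(\rho))}\le C\epsilon^\gamma .
\end{equation}
The constants depend only on $\Omega,\lambda,\Lambda_0,V,W_1,W_2,d,m$ and $\rho$.
\end{theorem}

Thus the logarithm in \cite[Theorem 1.1]{MV} is replaced by a power, under weaker assumptions. Since solutions are locally bounded under the hypotheses of \cite[Theorem 1.2]{MV}, the $L^\infty$ bound in that theorem also improves to $C\epsilon^\gamma$.

\begin{theorem}\label{th2}
Assume \eqref{ell}, and let $V=0$, $W_2=0$, $W_1\in L^n(\Omega)$. Let $n-2<d\le n$ and $m,\rho>0$. There exist $C$ and $\gamma\in(0,1)$, depending only on $\Omega,\lambda,\Lambda_0,W_1,d,m$ and $\rho$, such that
\[
\|\nabla u\|_{L^2(\Omega(\rho))}\le C\big(\sup_E|\nabla u|\big)^\gamma\|\nabla u\|_{L^2(\Omega)}^{1-\gamma}
\]
for every solution of \eqref{eq} and every $E\subset\Omega(\rho)$ with $\Hd(E)\ge m$.
\end{theorem}

The case $W_1=0$, together with the interior gradient estimate, gives a positive answer to \cite[Question 1]{LM}.

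Both theorems have the same proof, and throughout the article we refer to the following two cases:
\begin{itemize}
\item[(a)] $U=u$ and $\ell=n-1$;
\item[(b)] $V=0$, $W_2=0$, $U=\nabla u$ and $\ell=n-2$.
\end{itemize}
For the equations considered in \cite{MV} we also control the dependence on $m$, in the form of a Remez inequality.

\begin{theorem}\label{th3}
Assume in addition that $\partial\Omega$ is Lipschitz, that $u$ and the coefficients are real, and that $W_1,W_2\in L^s(\Omega)$ with $s>n$. In either case let $U\not\equiv0$, $\ell<d\le n$, $E\subset\Omega(\rho)$ and $\Hd(E)\ge m$, where $0<m\le1$. Then
\[
\|U\|_{L^2(\Omega)}\le\Big(\frac2m\Big)^{C\cN}\sup_E|U|,\qquad
\cN=1+\log\frac{\|U\|_{L^2(\Omega)}}{\|U\|_{L^2(\Omega(\rho))}},
\]
where $C$ does not depend on $u$, $E$ or $m$.
\end{theorem}

These statements are sharp in several respects. The polynomials $\operatorname{Re}(x_1+ix_2)^k$ show that nothing better than a power is possible in \eqref{holder}. The functions $x_1$ and $x_1x_2$ exclude $d=n-1$ in Theorem \ref{th1} and $d=n-2$ in Theorem \ref{th2}. If either exponent in \eqref{crit} is lowered, there are nontrivial solutions with compact support \cite{KT2}. Finally, a Remez inequality implies strong unique continuation, so by \cite{W2} Theorem \ref{th3} is false for $s=n\ge5$.

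Our constants come from compactness arguments. Unlike those of \cite{CET,MZ}, they are not explicit in terms of the coefficients.

\subsection{The structure of the article}
The proofs in \cite{MV,LM,MZ} rely on a doubling inequality that is uniform over all scales. Under \eqref{crit} there is no such inequality. We show instead that the doubling index can grow only slowly from one scale to the next, and that it decays geometrically outside a set of small content.

Section 2 contains notation and the results we quote. In Section 3 we prove a Carleman inequality, following the method of Wolff \cite{W1}. In Section 4 we turn it into a maximum principle for limits of normalized logarithms of solutions. This gives an almost sharp three sphere inequality. It also gives the main new step: points where the doubling index is large and nearly constant over many scales lie close to a plane of codimension two. That step should be compared with the simplex lemma of Logunov \cite{L}, which gives codimension one, and with the cone splitting of J.~Cheeger, A.~Naber and D.~Valtorta \cite{CNV}, where the frequency is bounded. Theorems \ref{th1} and \ref{th2} are proved in Section 5 by a counting argument adapted from \cite{CNV}. Section 6 contains the proof of Theorem \ref{th3}.

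\section{Preliminaries}
Here we fix notation, state three known results and compare solutions with harmonic functions.

\subsection{Notation and known results}
We write $B_r=B_r(0)$, $\|\cdot\|_t$ for the norm of $L^t(\R^n)$, and
\[
p=\frac{2n}{n-2},\qquad q=\frac{2n}{n+2},\qquad W=|W_1|+|W_2|.
\]
Further,
\begin{gather*}
H(x,r)=|B_r|^{-1/2}\|U\|_{L^2(B_r(x))},\\
\omega(x,r)=r\|\nabla g\|_{L^\infty(B_r(x))}+\|V\|_{L^{n/2}(B_r(x))}+\|W\|_{L^n(B_r(x))}.
\end{gather*}
Let $\ve\le1/2$. We call the coefficients \emph{$\ve$-small} in a ball $B$ if
\[
\|g-I\|_{L^\infty(B)}+\|\nabla g\|_{L^\infty(B)}+\|V\|_{L^{n/2}(B)}+\|W\|_{L^n(B)}\le\ve,
\]
and we then call a solution $u\in W^1_2(B)$ an \emph{$\ve$-solution}. If $r\le1$, the function $u(x+r\,\cdot)$ is again an $\ve$-solution in the corresponding ball.

The general equation is reduced to this situation by the maps
\[
\Psi_{x,r}(y)=x+r\,g(x)^{1/2}y.
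\]
The function $u\circ\Psi_{x,r}$ solves an equation of the form \eqref{eq} whose leading matrix equals $I$ at the origin. With $C=C(n,\lambda)$ and $r$ small,
\begin{equation}\label{affine}
u\circ\Psi_{x,r}\ \text{ is a }\ C\omega(x,Cr)\text{-solution in }B_n.
\end{equation}

Our first tool is Wolff's lemma \cite[Lemma 1]{W1}; see also \cite[Lemma 2.1]{CET}.

\begin{factI}
Let $\mu\neq0$ be a finite positive measure with compact support in $\R^n$, let $d\mu_k=e^{k\cdot x}d\mu$, and let $B$ be a closed ball. There are at most countably many points $k_j\in B$ and pairwise disjoint convex sets $G_j$ such that
\[
\mu_{k_j}(G_j)\ge\tfrac12\mu_{k_j}(\R^n),\qquad\sum_j|G_j|^{-1}\ge c_n|B|.
\]
\end{factI}

The second is the Stein--Tomas theorem in $\R^{n-1}$, see \cite[Chapter IX]{S}.

\begin{factII}
For $\psi\in L^2(\mathbf S^{n-2})$,
\[
\Big\|\int_{\mathbf S^{n-2}}e^{ix'\cdot\theta}\psi(\theta)\,d\theta\Big\|_{L^p(\R^{n-1})}\le C_n\|\psi\|_{L^2(\mathbf S^{n-2})}.
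\]
\end{factII}

The third is the doubling inequality \cite[Proposition 3.1]{MV}. It is used only in Section 6.

\begin{factIII}
Let $\Omega$ and the coefficients be as in Theorem \ref{th3}. There are $\rho_0>0$, $\kappa_0\in(0,1/4)$ and $C$ such that for every real solution $u\not\equiv0$, all $\rho<\rho_0$, $x\in\Omega(\rho)$ and $r<\kappa_0\rho$,
\[
\|u\|_{L^2(B_{2r}(x))}\le C\sup_{y\in\Omega(\rho/2)}\bigg(\frac{\|u\|_{L^2(B_\rho(y))}}{\|u\|_{L^2(B_{2\kappa_0\rho}(y))}}\bigg)^{C}\|u\|_{L^2(B_r(x))}.
\]
\end{factIII}

\subsection{Caccioppoli's inequality and harmonic approximation}

\begin{lemma}\label{l:approx}
Let $u$ solve \eqref{eq} in $B_r(x)$, let $\omega(x,r)$ be small in terms of $n$ and $\lambda$, and let $0<t<1$. Then
\begin{equation}\label{cacc}
\|\nabla u\|_{L^2(B_{tr}(x))}\le Cr^{-1}\|u\|_{L^2(B_r(x))}.
\end{equation}
Moreover, there is a solution $h$ of the constant coefficient equation $\di(g(x)\nabla h)=0$ in $B_{tr}(x)$ such that
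\begin{equation}\label{approx}
\|U-\tilde U\|_{L^2(B_{tr}(x))}\le C\omega(x,r)\|U\|_{L^2(B_r(x))},
\end{equation}
where $\tilde U=h$ in case {\rm(a)} and $\tilde U=\nabla h$ in case {\rm(b)}. Here $C=C(n,\lambda,t)$.
\end{lemma}

\begin{proof}
By scaling let $x=0$, $r=1$, and write $\omega=\omega(0,1)$. Test the equation with $\chi^2\bar u$, where $\chi$ is a cut-off function. By the H\"older and Sobolev inequalities the lower order terms contribute at most $C\omega(\|\chi\nabla u\|_2^2+\|u\nabla\chi\|_2^2)$, and \eqref{cacc} follows.

Let $h$ have the same trace as $u$ on $\partial B_t$, and put $z=u-h$. Then
\[
\int_{B_t}g(0)\nabla z\cdot\nabla\bar z=\int_{B_t}\big((g(0)-g)\nabla u+W_2u\big)\cdot\nabla\bar z-\int_{B_t}(Vu+W_1\cdot\nabla u)\bar z .
\]
Hence $\|z\|_{W^1_2(B_t)}\le C\omega\|u\|_{W^1_2(B_t)}$, and in case (b) only $\|\nabla u\|_{L^2(B_t)}$ appears on the right. Together with \eqref{cacc} this gives \eqref{approx}.
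\end{proof}

The lemma has the following consequence, which we call \emph{compactness}. If $u_i$ are $\ve_i$-solutions in a ball $B$, $\ve_i\to0$, and $U_i$ are bounded in $L^2(B)$, then a subsequence of $U_i$ converges in $L^2_{\rm loc}(B)$. The limit $U$ is a harmonic function in case (a) and the gradient of a harmonic function in case (b). For such $U$,
\begin{equation}\label{series}
H(x,r)^2=\sum_{k\ge0}c_kr^{2k},\qquad c_k\ge0,
\end{equation}
and $c_k=0$ exactly when the Taylor series of $U$ at $x$ has no term of degree $k$. In particular, $\log H(x,r)$ is convex in $\log r$ if $U\not\equiv0$.

\section{A Carleman inequality}
For a two-dimensional subspace $\Pi\subset\R^n$, let $\tr_\Pi$ denote the trace of a quadratic form restricted to $\Pi$. A real $C^2$ function $\phi$ is called \emph{pseudoconvex at $x$} if $\nabla\phi(x)\ne0$ and
\[
\tr_\Pi\nabla^2\phi(x)>0\quad\text{for every $\Pi$ that contains $\nabla\phi(x)$.}
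\]
This is H\"ormander's condition for the Laplacian. The aim of this section is the following statement.

\begin{proposition}\label{p:carl}
Let $\phi$ be a quadratic polynomial that is pseudoconvex at $0$. There is $r_0>0$ such that for any $r,\beta\in(0,r_0)$ one can find $\ve,\tau_0,C>0$ with the following property. Let the coefficients be $\ve$-small in $B_{3r}$, let $v\in W^1_2$, $F_0\in L^q$, $F_1\in L^2$ be supported in $B_r$, and let
\[
Pv-Vv-W_1\cdot\nabla v-\di(W_2v)=F_0+\di F_1 .
\]
Then for every $\tau\ge\tau_0$ there is $b\in\R^n$, $|b|\le\beta$, such that
\[
\|e^\Phi v\|_p\le C\big(\|e^\Phi F_0\|_q+\tau\|e^\Phi F_1\|_2\big),\qquad\Phi=\tau(\phi+b\cdot x).
\]
\end{proposition}

The method is that of \cite{W1}, and related inequalities are proved in \cite{KT1,CET,LBT}. We include a proof because we need Lipschitz $g$ and both first order terms in $L^n$ at the same time.

In the next two lemmas $r_0$ and $\ve$ are small, $\tau$ is large, and $b$ is any vector with $|b|\le r_0$. The constants do not depend on $\ve$, $\tau$ or $b$. Put $P_\Phi=e^\Phi Pe^{-\Phi}$, that is,
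\begin{equation}\label{form}
\langle P_\Phi w,y\rangle=-\int g(\nabla w-w\nabla\Phi)\cdot(\nabla y+y\nabla\Phi).
\end{equation}
Let $D_\tau w=|\nabla w|+\tau|w|$ and $\|w\|_{1,\tau}=\|D_\tau w\|_2$, and let $\|\cdot\|_{-1,\tau}$ be the dual norm.

\subsection{The estimate in $L^2$}

\begin{lemma}\label{l:L2}
If $w\in W^1_2$ is supported in $B_{2r}$, then
\[
\|w\|_{1,\tau}\le C\tau^{1/2}\|P_\Phi w\|_{-1,\tau}.
\]
\end{lemma}

\begin{proof}
The operator $P_\Phi$ is real, so we may take $w$ real. We first recall the proof of the classical inequality
\begin{equation}\label{classical}
\tau^{1/2}\|w\|_{1,\tau}\le C\|P_\Phi w\|_2,\qquad w\in C_0^\infty(B_{3r}).
\end{equation}
Let $e=\nabla\phi(0)$ and $Q=\nabla^2\phi$. By pseudoconvexity there is $t\in\R$ such that $(Q-tI)e\cdot e>0$ and $Q+tI$ is positive definite on $e^\perp$. Then the form $(Q+tI)\zeta\cdot\zeta+C(e\cdot\zeta)^2$ is positive definite on $\R^n$ for large $C$. Put
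\begin{gather*}
Z=g(\nabla\phi+b),\qquad a=Z\cdot(\nabla\phi+b),\qquad\nu=\tr Q+2t,\\
Sw=Pw+\tau^2aw,\qquad Tw=-2Z\cdot\nabla w-\nu w,
\end{gather*}
so that $P_\Phi w=Sw+\tau Tw+\tau(\nu-\di Z)w$. Integration by parts gives
\begin{align*}
\int Sw\,Tw&=\int\big(2g^{ik}\partial_kZ^j-\partial_k(Z^kg^{ij})+\nu g^{ij}\big)\partial_iw\,\partial_jw\\
&\qquad+\tau^2\int\big(\di(aZ)-\nu a\big)w^2\\
&=2\int(Q+tI)\nabla w\cdot\nabla w+2\tau^2\big((Q-tI)e\cdot e\big)\int w^2\\
&\qquad+O(r_0+\ve)\|w\|_{1,\tau}^2.
\end{align*}
Also $2\|e\cdot\nabla w\|_2\le\|Tw\|_2+C(r_0+\ve+\tau^{-1})\|w\|_{1,\tau}$. Therefore
\[
c\tau\|w\|_{1,\tau}^2\le2\tau\int Sw\,Tw+C\tau\|Tw\|_2^2\le\|Sw+\tau Tw\|_2^2.
\]
The right-hand side is at most $2\|P_\Phi w\|_2^2+C\|w\|_{1,\tau}^2$, and \eqref{classical} follows.

Now let $J$ be the convolution with a standard mollifier of radius $\delta/\tau$, $0<\delta<1$. For Lipschitz $\alpha$, Friedrichs' lemma gives $\|[\alpha,J]z\|_{1,\tau}\le C\|z\|_2$. Since $g,Z,a$ are Lipschitz and $\di Z$ is bounded, $\|[P_\Phi,J]w\|_2\le C\|w\|_{1,\tau}$. Moreover $\|JP_\Phi w\|_2\le C_\delta\tau\|P_\Phi w\|_{-1,\tau}$. Applying \eqref{classical} to $Jw$, we get
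\begin{align*}
\tau\|w\|_2&\le\|Jw\|_{1,\tau}+\delta\|\nabla w\|_2\\
&\le C_\delta\tau^{1/2}\|P_\Phi w\|_{-1,\tau}+(C\tau^{-1/2}+\delta)\|w\|_{1,\tau}.
\end{align*}
On the other hand, \eqref{form} with $y=w$ gives
$\|w\|_{1,\tau}\le C(\tau\|w\|_2+\|P_\Phi w\|_{-1,\tau})$. It remains to fix a small $\delta$.
\end{proof}

\subsection{Freezing the coefficients}

\begin{lemma}\label{l:Lp}
Let $w\in W^1_2$ be supported in $B_r$ and let $P_\Phi w=F_0+\di F_1$. Then for every set $G$ of finite measure
\begin{equation}\label{Lp}
\|w\|_p+\frac{\|D_\tau w\|_{L^2(G)}}{1+\tau|G|^{1/n}}\le C\big(\|F_0\|_q+\tau\|F_1\|_q+\|F_1\|_2\big).
\end{equation}
\end{lemma}

Choose balls $\cB_j\subset B_{2r}$ of radius $\tau^{-1/2}$ with bounded overlap, and real functions $\chi_j\in C_0^\infty(\cB_j)$ such that $|\chi_j|\le1$, $|\nabla\chi_j|\le C\tau^{1/2}$ and $\sum\chi_j^2=1$ near $\overline{B_r}$. Let $P_j$ be defined by \eqref{form} with $g$ and $\nabla\Phi$ replaced by their values $g_j$ and $\zeta_j$ at the center of $\cB_j$. Its symbol is
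\[
\sigma_j(\xi)=g_j(i\xi-\zeta_j)\cdot(i\xi-\zeta_j),
\]
and $|\zeta_j|$ is comparable to $\tau$. The weight $m_j=|\sigma_j|+\tau^{3/2}$ is even, so the norms
\[
\|z\|_{X_j}=\|m_j^{1/2}\hat z\|_2,\qquad\|h\|_{Y_j}=\|m_j^{-1/2}\hat h\|_2
\]
are dual to each other. Since $|\sigma_j|\ge c|\xi|^2$ for $|\xi|\ge C\tau$, we have
\begin{equation}\label{XY}
\|z\|_{1,\tau}\le C\tau^{1/4}\|z\|_{X_j},\qquad\|h\|_{Y_j}\le C\tau^{1/4}\|h\|_{-1,\tau}.
\end{equation}
The following embedding goes back to \cite{KRS}; in this form see \cite{H}.

\begin{claim}
For every $z\in W^1_2(\R^n)$ there are functions $z',z''\ge0$ such that
\begin{equation}\label{emb}
|z|\le z',\qquad D_\tau z\le\tau z'+z'',\qquad\|z'\|_p+\|z''\|_2\le C\|z\|_{X_j}.
\end{equation}
\end{claim}

\begin{proof}
We first show that $\|z\|_p\le C\||\sigma_j|^{1/2}\hat z\|_2$. This inequality is invariant under dilations, so after a linear change of variables we may assume that $\sigma_j=1-|\xi|^2-2i\xi_n$. Let $\delta(\xi)$ be the distance from $\xi$ to the sphere $\{\xi_n=0,\ |\xi'|=1\}$. Then $|\sigma_j|\ge c\delta$. Where $\delta\ge1/2$ we also have $|\sigma_j|\ge c|\xi|^2$, and these frequencies are covered by the Sobolev inequality.

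For dyadic $t\le1/2$ let $z_t$ be the part of $z$ with frequencies in $\{t/2\le\delta<t\}$. Theorem II, polar coordinates in $\xi'$ and the Cauchy inequality give $\|z_t(\cdot,x_n)\|_{L^p}\le Ct^{1/2}\|z_t(\cdot,x_n)\|_{L^2}$. By Bernstein's inequality in $x_n$ and Minkowski's inequality,
\[
\|z_t\|_p\le Ct^{1/n}\|z_t\|_{L^2_{x_n}L^p_{x'}}\le Ct^{1/n+1/2}\|z_t\|_2\le Ct^{1/n}\||\sigma_j|^{1/2}\hat z\|_2 .
\]
Summation over $t$ proves the inequality.

In the original variables, let $z_0$ be the part of $z$ with frequencies $|\xi|\le C\tau$. Then $\|\nabla z_0\|_{X_j}\le C\tau\|z\|_{X_j}$, and we can take $z'=|z|+\tau^{-1}|\nabla z_0|$ and $z''=|\nabla(z-z_0)|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:Lp}]
Put $h=P_\Phi w$ and $\Lambda^2=\sum_j\|\chi_jh\|_{Y_j}^2$. Note that $D_\tau(\chi_jz)\le C\mathbf 1_{\cB_j}D_\tau z$. By \eqref{emb} and duality,
\[
\|\chi_jh\|_{Y_j}\le C\big(\|F_0\|_{L^q(\cB_j)}+\tau\|F_1\|_{L^q(\cB_j)}+\|F_1\|_{L^2(\cB_j)}\big).
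\]
As $q<2$, the number $\Lambda$ is bounded by the right-hand side of \eqref{Lp}.

On $\cB_j$ we have $|g-g_j|\le C\tau^{-1/2}$ and $|\nabla\Phi-\zeta_j|\le C\tau^{1/2}$. It follows from \eqref{form} that both $R=P_\Phi(\chi_jz)-\chi_jP_jz$ and $R=P_j(\chi_jz)-\chi_jP_\Phi z$ satisfy
\begin{equation}\label{freeze}
|\langle R,y\rangle|\le C\tau^{-1/2}\int_{\cB_j}D_\tau z\,D_\tau y,\qquad z,y\in W^1_2(\R^n).
\end{equation}

Define $z_j$ by $\hat z_j=\sigma_j^{-1}\widehat{\chi_jh}$ where $|\sigma_j|>\tau^{3/2}$, and $\hat z_j=0$ elsewhere. Then $\|z_j\|_{X_j}\le2\|\chi_jh\|_{Y_j}$, and
\[
\|z_j\|_{1,\tau}\le C\tau^{1/4}\|\chi_jh\|_{Y_j},\qquad\|P_jz_j-\chi_jh\|_2\le C\tau^{3/4}\|\chi_jh\|_{Y_j}.
\]
The function $\tilde w=\sum\chi_jz_j$ is supported in $B_{2r}$ and $\|\tilde w\|_{1,\tau}\le C\tau^{1/4}\Lambda$. Further,
\[
P_\Phi(\tilde w-w)=\sum_j\big(P_\Phi(\chi_jz_j)-\chi_jP_jz_j\big)+\sum_j\chi_j(P_jz_j-\chi_jh).
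\]
By \eqref{freeze} and the bounded overlap, each sum has $\|\cdot\|_{-1,\tau}$-norm at most $C\tau^{-1/4}\Lambda$. Lemma \ref{l:L2}, applied to $\tilde w-w$, now yields $\|w\|_{1,\tau}\le C\tau^{1/4}\Lambda$.

Next, $m_j^{1/2}\le|\sigma_j|m_j^{-1/2}+\tau^{3/4}$. Using \eqref{freeze} and \eqref{XY}, we obtain
\begin{align*}
\|\chi_jw\|_{X_j}&\le\|P_j(\chi_jw)\|_{Y_j}+\tau^{3/4}\|\chi_jw\|_2\\
&\le\|\chi_jh\|_{Y_j}+C\tau^{-1/4}\|D_\tau w\|_{L^2(\cB_j)}.
\end{align*}
Hence $\sum\|\chi_jw\|_{X_j}^2\le C\Lambda^2$. We write $w=\sum\chi_j(\chi_jw)$ and apply \eqref{emb} to each $\chi_jw$. Since $p>2$, this gives $|w|\le w'$ and $D_\tau w\le\tau w'+w''$ with $\|w'\|_p+\|w''\|_2\le C\Lambda$. Finally, $\|w'\|_{L^2(G)}\le|G|^{1/n}\|w'\|_p$.
\end{proof}

\subsection{Choice of the weight}
\begin{proof}[Proof of Proposition \ref{p:carl}]
We apply Lemma \ref{l:Lp} to $w=e^\Phi v$, using the identity $e^\Phi\di F=\di(e^\Phi F)-e^\Phi\nabla\Phi\cdot F$. The functions $D_\tau w$ and $e^\Phi D_\tau v$ are comparable, and $\|Vw\|_q+\|W_2w\|_2\le\ve\|w\|_p$. Thus, for small $\ve$ and all $b$ and $G$,
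\begin{multline}\label{pre}
\|e^\Phi v\|_p+\frac{\|e^\Phi D_\tau v\|_{L^2(G)}}{1+\tau|G|^{1/n}}\\
\le C\big(\|e^\Phi F_0\|_q+\tau\|e^\Phi F_1\|_2+\|e^\Phi WD_\tau v\|_q\big).
\end{multline}
Extend $W$ by zero outside $B_{3r}$ and let $d\mu=(e^{\tau\phi}WD_\tau v)^qdx$. We may assume that $\mu\ne0$. Apply Theorem I with the ball $\{|k|\le q\tau\beta\}$. Since
\[
\sum_j\int_{G_j}W^n\le\ve^n,\qquad\sum_j|G_j|^{-1}\ge c(\tau\beta)^n,
\]
one of the sets, $G=G_j$, has finite measure and satisfies $\tau|G|^{1/n}\|W\|_{L^n(G)}\le C\ve/\beta$. For $b=k_j/(q\tau)$ we get
\[
\|e^\Phi WD_\tau v\|_q\le2\|W\|_{L^n(G)}\|e^\Phi D_\tau v\|_{L^2(G)}\le\frac{C\ve}\beta\,\frac{\|e^\Phi D_\tau v\|_{L^2(G)}}{1+\tau|G|^{1/n}}.
\]
If $\ve/\beta$ is small, this term is absorbed by the left-hand side of \eqref{pre}.
\end{proof}

\section{Logarithmic limits and three sphere inequality}
Solutions with bounded doubling index are close to harmonic functions. When the index is large we pass to a limit of another kind, modelled on the indicator of an entire function and on the rate function of large deviation theory.

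\subsection{A maximum principle from Carleman's estimate}
Let $D$ be a ball or $\R^n$, and let $\ve_i\to0$, $\tau_i\to\infty$. Suppose that in each ball $B\subset\subset D$, for large $i$, the function $u_i$ is an $\ve_i$-solution and $\|U_i\|_{L^2(B)}\le e^{C_B\tau_i}$. After passing to a subsequence, the limit
\[
\Lambda(B)=\lim_{i\to\infty}\tau_i^{-1}\log\|U_i\|_{L^2(B)}\in[-\infty,\infty)
\]
exists for all open balls $B\subset\subset D$ with rational center and radius. We call
\[
f(x)=\inf\{\Lambda(B):x\in B\}
\]
a \emph{logarithmic limit}. It is upper semicontinuous. Let $\phi$ be continuous, $K\subset D$ compact and $G\subset\subset D$ open. Covering $K$ by finitely many small balls, and taking small balls inside $G$, we see that
\begin{equation}\label{LD}
\begin{split}
\limsup\tau_i^{-1}\log\|e^{\tau_i\phi}U_i\|_{L^2(K)}&\le\max_K(f+\phi),\\
\liminf\tau_i^{-1}\log\|e^{\tau_i\phi}U_i\|_{L^2(G)}&\ge\sup_G(f+\phi).
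\end{split}
\end{equation}
In case (a), by \eqref{cacc}, the first inequality remains true with $\nabla u_i$ in place of $U_i$.

\begin{proposition}\label{p:max}
Let $f$ be a logarithmic limit, $f(x_0)>-\infty$, and let $\phi$ be pseudoconvex at $x_0$. Then $f+\phi$ does not have a local maximum at $x_0$.
\end{proposition}

\begin{proof}
Suppose that it does. We may assume that $x_0=0$ and $f(0)+\phi(0)=0$.

\emph{Case} (a). Replace $\phi$ by its Taylor polynomial of degree two minus a small multiple of $|x|^2$. The new function is pseudoconvex at $0$ and the maximum is strict. Hence there are $r<r_0$ and $c>0$ such that $B_{3r}\subset\subset D$ and $f+\phi\le-4c$ on $K=\overline{B_r}\setminus B_{r/2}$. Fix $\beta<r_0$ with $\beta r\le c$, and $\chi\in C_0^\infty(B_r)$ with $\chi=1$ on $B_{r/2}$. For large $i$, Proposition \ref{p:carl} applies to $v=\chi u_i$ with $\tau=\tau_i$ and
\[
F_0=g\nabla\chi\cdot\nabla u_i-u_i(W_1+W_2)\cdot\nabla\chi,\qquad F_1=u_ig\nabla\chi,
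\]
where the coefficients are those of the $i$-th equation. Since $|b\cdot x|\le c$ on $B_r$, H\"older's inequality gives
\[
\|e^{\tau_i\phi}u_i\|_{L^2(B_{r/2})}\le C\tau_ie^{2c\tau_i}\big\|e^{\tau_i\phi}(|u_i|+|\nabla u_i|)\big\|_{L^2(K)}.
\]
By \eqref{LD} this implies $0\le2c-4c$, a contradiction.

\emph{Case} (b). We subtract suitable constants from $u_i$. Let $e=\nabla\phi(0)$. Take a positive multiple $z$ of $e$ so small that $B_{2|z|}\subset\subset D$, and that $f+\phi\le0$ and $|\nabla\phi-e|\le|e|/2$ in $B_{2|z|}$. Put $r=|z|/8$. Then $\phi$ increases along every segment going from $B_r$ to $B_r(z)$.

Let $c_i$ be the mean of $u_i$ over $B_r(z)$. For a ball $B\subset B_r$, let $T$ be the convex hull of $B\cup B_r(z)$. On $\overline T$ we have $f\le-\phi\le-\inf_B\phi$, and by the Poincar\'e inequality
\[
\|u_i-c_i\|_{L^2(B)}\le C_T\|\nabla u_i\|_{L^2(T)}.
\]
The functions $u_i-c_i$ are $\ve_i$-solutions. So a subsequence of them has a logarithmic limit $\tilde f$ in $B_r$, in the sense of case (a), and $\tilde f\le-\phi$ by \eqref{LD}. On the other hand, $\tilde f\ge f$ by \eqref{cacc}. Thus $\tilde f+\phi$ has a finite maximum at $0$, which is impossible by case (a).
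\end{proof}

Put $M(x,r)=\max_{\overline{B_r(x)}}f$ for $0<r<\dist(x,\partial D)$, and let $H_i$ be the function $H$ associated with $U_i$.

\begin{lemma}\label{l:convex}
The function $M(x,\cdot)$ is either identically $-\infty$, or finite and convex in $\log r$. If $x_i\to x$, then $\tau_i^{-1}\log H_i(x_i,r)\to M(x,r)$.
\end{lemma}

\begin{proof}
Let $x=0$ and $r_1<r_2$. Let $\eta$ be a strictly increasing affine function with $\eta(\log r_j)\ge M(0,r_j)$, $j=1,2$, and put
\[
\eta_\delta(t)=\eta(t)+\delta(t-\log r_1)(\log r_2-t),\qquad\phi(y)=-\eta_\delta(\log|y|).
\]
For small $\delta>0$ and $r_1\le|y|\le r_2$, the gradient of $\phi$ is a nonzero multiple of $y$, and $\tr_\Pi\nabla^2\phi(y)=2\delta|y|^{-2}$ whenever $y\in\Pi$. By Proposition \ref{p:max}, $f+\phi\le0$ in this annulus. Letting $\delta\to0$ we get $M(0,r)\le\eta(\log r)$ for $r_1\le r\le r_2$, which proves the first statement. The second follows from \eqref{LD} and the continuity of $M(x,\cdot)$.
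\end{proof}

\subsection{Three sphere inequality}

\begin{proposition}\label{p:mono}
For any $A\ge2$ and $\kappa,\theta>0$ there is $\ve>0$ with the following property. If $u$ is an $\ve$-solution in $B_1$, $N\ge\kappa$ and $H(0,1)\le A^NH(0,A^{-1})$, then
\[
H(0,A^{-1})\le A^{e^\theta N}H(0,A^{-2}).
\]
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $u_i,N_i$ with $\ve_i\to0$ and $H_i(0,A^{-1})=1$. Along a subsequence, $N_i^{-1}\log H_i(0,r)$ converges for $r<1$ to a function $M(r)$ that is convex in $\log r$. This follows from compactness and \eqref{series} if $N_i$ is bounded, and from Lemma \ref{l:convex} with $\tau_i=N_i$ if $N_i\to\infty$. But
\[
M(A^{-2})\le-e^\theta\log A,\qquad M(A^{-1})=0,\qquad\limsup_{r\to1}M(r)\le\log A,
\]
which contradicts convexity.
\end{proof}

\begin{corollary}\label{c:chain}
Assume \eqref{ell} and \eqref{crit}, and let $0<r\le\rho$. There are $C$ and $\alpha\in(0,1)$ such that for every solution in $\Omega$ and every $x\in\Omega(\rho)$
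\[
\|U\|_{L^2(\Omega(\rho))}\le C\|U\|_{L^2(B_r(x))}^\alpha\|U\|_{L^2(\Omega)}^{1-\alpha}.
\]
In particular, if $U$ vanishes on a ball, then $U\equiv0$.
\end{corollary}

\begin{proof}
Take $A=2$, $\kappa=1$, $e^\theta=2$ and $2^N=2^{1+n/2}H(0,1)/H(0,1/2)$ in Proposition \ref{p:mono}. For $\ve$-solutions in $B_1$ we obtain
\begin{equation}\label{three}
\|U\|_{L^2(B_{1/2})}\le C\|U\|_{L^2(B_{1/4})}^{1/3}\|U\|_{L^2(B_1)}^{2/3};
\end{equation}
if $H(0,1/2)=0$ this is trivial.

Let $K\subset\Omega$ be a connected compact set that contains $\Omega(\rho)$. By the absolute continuity of the integral, $\omega(y,t)\to0$ as $t\to0$, uniformly on $K$. Fix $t$ so small that $\Psi_{y,t}(B_1)\subset B_r(y)$ and that, by \eqref{affine}, inequality \eqref{three} applies to $u\circ\Psi_{y,t}$ for all $y\in K$. By \eqref{ell}, $\Psi_{y',t}(B_{1/4})\subset\Psi_{y,t}(B_{1/2})$ if $|y-y'|\le ct$. Any two points of $K$ are joined by a bounded number of such steps, and a bounded number of the sets $\Psi_{y,t}(B_{1/4})$ cover $K$. The statement follows by iterating \eqref{three}.
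\end{proof}

\subsection{A rigidity lemma}
The next lemma is responsible for codimension two.

\begin{lemma}\label{l:rigid}
Let $f$ be a logarithmic limit in $\R^n$. Let $a_0=0$ and let $a_1,\dots,a_{n-1}$ be linearly independent. If $f(x)\le\log|x-a_j|$ for all $x$ and all $j=0,\dots,n-1$, then $f(x)<\log|x|$ for every $x\ne0$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma=\{x\ne0:f(x)=\log|x|\}$ is not empty. By semicontinuity, $\Gamma$ is closed in $\R^n\setminus\{0\}$. For $x\in\Gamma$ we have $|x|\le|x-a_j|$, that is, $x\cdot a_j\le|a_j|^2/2$. For $0<\delta<1$ consider
\[
\psi(x)=\sum_{j=1}^{n-1}\big(x\cdot a_j+e^{x\cdot a_j}\big)+\delta\big(\log|x|-|x|^2\big).
\]
Each term of the sum is bounded above on $\Gamma$. The last term is negative and tends to $-\infty$ at $0$ and at infinity. So $\psi$ attains its maximum over $\Gamma$ at a point $y$. Comparison with a fixed point of $\Gamma$ shows that $y\cdot a_j\ge-C$ for all $j$, with $C$ independent of $\delta$.

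Every two-dimensional subspace $\Pi$ contains a unit vector $\xi$ from the span of $a_1,\dots,a_{n-1}$. Also
\begin{equation}\label{trlog}
\tr_\Pi\nabla^2\log|x|=2|x|^{-4}\dist(x,\Pi)^2\ge0.
\end{equation}
Hence, for all $\Pi$,
\[
\tr_\Pi\nabla^2\psi(y)\ge\sum_je^{y\cdot a_j}(\xi\cdot a_j)^2-4\delta\ge c-4\delta,
\]
where $c\in(0,1)$ does not depend on $\delta$ or $\Pi$. Fix $\delta=c/8$ and put $\tilde\psi(x)=\psi(x)-|x-y|^4$. Then $y$ is the only maximum point of $\tilde\psi$ on $\Gamma$. Choose a closed ball $B$ centered at $y$ such that $0\notin B$ and $\tr_\Pi\nabla^2\tilde\psi\ge c/4$ on $B$ for all $\Pi$.

For $t>0$ let $\phi_t=-\log|x|+t\tilde\psi$, and let $y_t$ be a maximum point of $f+\phi_t$ on $B$. Comparing with the value at $y$, we find
\[
0\ge f(y_t)-\log|y_t|\ge t\big(\tilde\psi(y)-\tilde\psi(y_t)\big).
\]
So every limit point $z$ of $y_t$ as $t\to0$ lies in $\Gamma$ and satisfies $\tilde\psi(z)\ge\tilde\psi(y)$. Thus $y_t\to y$, and $y_t$ is an interior point of $B$ for small $t$.

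Now $\nabla\phi_t(y_t)=-y_t/|y_t|^2+O(t)$. If $\Pi$ contains this vector, then $\dist(y_t,\Pi)\le Ct$, and \eqref{trlog} gives
\[
\tr_\Pi\nabla^2\phi_t(y_t)\ge ct/4-Ct^2.
\]
For small $t$ the function $\phi_t$ is therefore pseudoconvex at $y_t$, contrary to Proposition \ref{p:max}.
\end{proof}

\subsection{Points of almost constant doubling index}
Let $Q_0=[-\frac12,\frac12)^n$, and let $u$ be a solution in $B_n$ such that $U$ does not vanish identically on any ball. Given an integer $A\ge2$, we define the doubling indices
\[
N_k(x)=\log_A\frac{H(x,A^{-k})}{H(x,A^{-k-1})},\qquad x\in Q_0,\quad k\ge0.
\]
Given also $\kappa>0$ and an integer $L$, we say that $x$ is \emph{pinched at step $k$} if $k\ge L$, $N_k(x)\ge\kappa$ and
\[
e^{-1/L}\le N_j(x)/N_k(x)\le e^{1/L}\quad\text{for }|j-k|\le L.
\]
No upper bound on $N_k(x)$ is imposed.

\begin{proposition}\label{p:flat}
For any $A$ and $\kappa$ there is $L\ge2$ with the following property. Let $u$ be a $1/L$-solution in $B_n$ and let $Q\subset Q_0$ be a cube with side $A^{-k}$. Then the points of $Q$ that are pinched at step $k$ lie within distance $A^{-k-1}$ of an affine plane of dimension $\ell$.
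\end{proposition}

\begin{proof}
Suppose that the statement fails for every $L=i$. In the $i$-th counterexample we can choose successively $\ell+2$ pinched points of $Q$, each at distance at least $A^{-k-1}$ from the affine hull of the previous ones. Let $\nu_{i,0},\dots,\nu_{i,\ell+1}$ be the values of $N_k$ at these points, relabelled so that $\tau_i=\nu_{i,0}$ is the largest.

We move the corresponding point to the origin and dilate by $A^k$. This gives $1/i$-solutions $u_i$ in $B_{A^i}$, which we normalize by $H_i(0,1)=1$, and points $a_{i,j}$. Along a subsequence $a_{i,j}\to a_j$, where $a_0=0$ and $a_1,\dots,a_{\ell+1}$ are linearly independent. If $r$ is a fixed integer power of $A$, pinching gives
\begin{equation}\label{pinch}
\log H_i(a_{i,j},r)=\log H_i(a_{i,j},1)+(1+o(1))\,\nu_{i,j}\log r.
\end{equation}
After passing to a further subsequence, there are two possibilities.

\emph{The sequence $\tau_i$ is bounded.} We may assume that $\nu_{i,j}\to\nu_j\ge\kappa$ and, by compactness, that $U_i\to U\not\equiv0$ in $L^2_{\rm loc}(\R^n)$. For the limit, $H(a_j,r)=H(a_j,1)r^{\nu_j}$ for all integer powers $r$ of $A$. By \eqref{series}, $U$ is a homogeneous polynomial in $x-a_j$ of degree $\nu_j$, and so $\nu_j=\deg U>0$ for all $j$. Subtracting the Euler identities at $a_0$ and $a_j$, we get $(a_j\cdot\nabla)U=0$ for $j=1,\dots,\ell+1$.

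In case (a) it follows that $U$ is constant. In case (b) the matrix $\nabla U$ is symmetric, has zero trace and vanishes on a fixed hyperplane of $\R^n$, so again $U$ is constant. This contradicts $\deg U>0$.

\emph{The sequence $\tau_i$ tends to infinity.} We may assume that $\nu_{i,j}/\tau_i\to\nu_j$ and that there is a logarithmic limit $f$ in $\R^n$. By Lemma \ref{l:convex}, $M(0,1)=0$, and hence all the functions $M(a_j,\cdot)$ are finite. By \eqref{pinch},
\[
M(a_j,r)=M(a_j,1)+\nu_j\log r
\]
for all integer powers $r$ of $A$, and then, by convexity, for all $r>0$. In particular $M(0,r)=\log r$. For large $r$ this gives
\[
\log(r-|a_j|)\le M(a_j,r)\le\log(r+|a_j|),
\]
so $\nu_j=1$ and $M(a_j,1)=0$. Thus $f(x)\le\log|x-a_j|$ for all $x$ and $j$. Since $M(0,1)=0$, there is a point $x$ with $|x|=1$ and $f(x)=0$. As $\ell+1\ge n-1$, this contradicts Lemma \ref{l:rigid}.
\end{proof}

\section{Propagation of smallness}
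We shall find a point of $E$ at which the doubling indices decay geometrically until they become small. The value of $U$ at such a point controls the norm of $U$ on a ball of fixed size.

\subsection{From a small doubling index to the value at a point}
The next lemma is proved by a standard iteration of Campanato type.

\begin{lemma}\label{l:point}
For every $A\ge2$ there is $\kappa\in(0,1/2)$ with the following property. Let $u$ be a $\kappa$-solution in $B_1$ such that
\[
\sum_{j\ge0}\omega(0,2^{-j})\le\kappa,\qquad H(0,1)\le A^\kappa H(0,A^{-1}).
\]
Then $0$ is a Lebesgue point of $U$ and $|U(0)|\ge\frac12H(0,A^{-1})$.
\end{lemma}

\begin{proof}
Let $r_j=t^j/A$, where $0<t\le1/4$, and let $H_j=H(0,r_j)$. We may assume that $H_0=1$. Denote by $c_j$ the mean of $U$ over $B_{r_j}$, and put $O_j=|B_{r_j}|^{-1/2}\|U-c_j\|_{L^2(B_{r_j})}$.

First, $O_0$ tends to zero with $\kappa$, uniformly in $u$. Indeed, by compactness, any sequence of such solutions with $\kappa\to0$ has a subsequence with a harmonic limit for which $H(0,1)\le H(0,A^{-1})$. By \eqref{series} this limit is constant.

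We use \eqref{approx} in $B_{r_j/2}$ and the interior gradient estimate for $\tilde U-c_j$ to get
\[
O_{j+1}\le C_1tO_j+Ct^{-n/2}\omega(0,r_j)H_j .
\]
Fix $t=t(n)$ with $C_1t\le1/2$. By the triangle inequality,
\[
|c_{j+1}-c_j|+|H_{j+1}-H_j|\le CO_j.
\]
Suppose that $H_j\le2$ for $j\le J$. Then $\sum_{j\le J}O_j\le2O_0+C\kappa$, and so $|H_{J+1}-1|\le C(O_0+\kappa)\le1/2$ if $\kappa$ is small. By induction these bounds hold for all $J$. Hence $O_j\to0$ and $c_j$ converges, so that $0$ is a Lebesgue point and $|U(0)|=\lim H_j\ge1/2$.
\end{proof}

\subsection{Decay of the doubling index}

\begin{proposition}\label{p:local}
Let $\ell<d\le n$. There are an integer $A\ge2$ and numbers $\ve,C>0$, depending only on $n$ and $d$, with the following property. Let $u$ be an $\ve$-solution in $B_n$ such that $U$ does not vanish identically on any ball. Let $E\subset Q_0$, $\Hd(E)\ge m$, $0<m\le1$, and suppose that
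\begin{equation}\label{dini}
\sum_{j\ge0}\omega(x,2^{-j})\le\ve\quad\text{for all }x\in E.
\end{equation}
Then there are an integer $1\le K\le C\log(2/m)$ and a Lebesgue point $x\in E$ of $U$ such that
\[
H(x,1)\le|U(x)|\exp\big(CK\max\{1,N_0(x),\dots,N_K(x)\}\big).
\]
Moreover, $N_k(x)\le e^k\max\{1,N_0(x)\}$ for all $k$.
\end{proposition}

\begin{proof}
Divide $Q_0$ into half-open cubes with side $A^{-k}$, called cubes of rank $k$. There is $C_n\ge1$ such that the $A^{-k-1}$-neighborhood of an $\ell$-dimensional plane meets at most $C_nA^\ell$ cubes of rank $k+1$ inside a given cube of rank $k$.

The parameters are chosen in the following order. Put $\sigma=(d-\ell)/4$ and fix $A$ with $A^{2\sigma}\ge4C_n$. Take $\kappa$ from Lemma \ref{l:point} and $L$ from Proposition \ref{p:flat}. Put $\theta=\sigma/(6L^2)$, and take $\ve\le\min\{\kappa,1/L\}$ from Proposition \ref{p:mono}. Then
\begin{equation}\label{slow}
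N_{k+1}(x)\le e^\theta\max\{N_k(x),\kappa\},\qquad x\in Q_0,
\end{equation}
which gives the last statement of the proposition.

For $k\ge1$ let
\[
S_k=\big\{x\in Q_0:\ N_j(x)>\kappa\text{ for }0\le j\le k,\quad N_k(x)\ge e^{-\theta k}N_0(x)\big\}.
\]
We claim that
\begin{equation}\label{content}
\Hd(S_k)\le C2^{-k}.
\end{equation}
Let $x\in S_k$ and $\delta_j=\log(N_{j+1}(x)/N_j(x))$, $0\le j<k$. By \eqref{slow}, $\delta_j\le\theta$, while $\sum\delta_j\ge-\theta k$. Hence $\sum|\delta_j|\le3\theta k$. If $L\le j\le k-L$ and $x$ is not pinched at step $j$, then
\[
|\delta_{j-L}|+\dots+|\delta_{j+L-1}|>1/L.
\]
Each $\delta_i$ occurs in at most $2L$ of these sums, so there are at most $6L^2\theta k=\sigma k$ such steps. Thus $x$ is pinched at every step in $\{0,\dots,k-1\}\setminus J$, for some set $J$ with at most $2L+\sigma k$ elements.

There are at most $2^k$ sets $J\subset\{0,\dots,k-1\}$. Fix one of them and consider the corresponding points of $S_k$. Inside a cube of rank $j<k$ they meet at most $C_nA^\ell$ cubes of rank $j+1$ if $j\notin J$, by Proposition \ref{p:flat}, and at most $A^n\le A^{\ell+2}$ such cubes if $j\in J$. Therefore $S_k$ meets at most $(2C_nA^\ell)^kA^{4L+2\sigma k}$ cubes of rank $k$, and
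\[
\Hd(S_k)\le C\big(2C_nA^{\ell+2\sigma-d}\big)^k=C\big(2C_nA^{-2\sigma}\big)^k.
\]
This proves \eqref{content}.

By \eqref{content} there are $1\le K\le C\log(2/m)$ and a point $x\in E$ that lies in no $S_k$ with $k\ge K$. Let $k^*$ be the first index for which $N_{k^*}(x)\le\kappa$. For $K\le k<k^*$ we have
\[
\kappa<N_k(x)<e^{-\theta k}N_0(x).
\]
Hence $k^*$ is finite, and
\[
\Sigma:=\sum_{k=0}^{k^*}N_k(x)\le(K+C)\max\{1,N_0(x),\dots,N_K(x)\}.
\]
By \eqref{dini}, Lemma \ref{l:point} applies to $u(x+A^{-k^*}\cdot)$. It gives
\[
2|U(x)|\ge H(x,A^{-k^*-1})=A^{-\Sigma}H(x,1).\qedhere
\]
\end{proof}

\subsection{Localization}\label{s:loc}
We return to a solution in $\Omega$ with $U\not\equiv0$. By Corollary \ref{c:chain}, $U$ does not vanish identically on any ball. Let $E\subset\Omega(\rho)$ and $\Hd(E)\ge m$, where $0<m\le1$. In this subsection the constants do not depend on $u$, $E$ or $m$.

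Condition \eqref{dini} need not hold at every point, but the exceptional set is small. Let $d\mu=(|V|^{n/2}+W^n)dx$ in $\Omega$, and put $T=2\cdot5^d(1+\mu(\Omega))/m$. By the Vitali covering lemma, the points $x\in E$ such that $\mu(B_r(x))>Tr^d$ for some $r\le\rho$ form a set of content at most $5^d\mu(\Omega)/T\le m/2$. The remaining part $E'$ of $E$ has content at least $m/2$, and
\begin{equation}\label{morrey}
\omega(x,r)\le Cr+(Tr^d)^{2/n}+(Tr^d)^{1/n},\qquad x\in E',\quad r\le\rho.
\end{equation}

Let $r_*=c_*m^{1/d}$, where $c_*$ is a small constant. Cover $\Omega(\rho)$ by $Cr_*^{-n}$ sets of diameter less than $\sqrt\lambda\,r_*/2$. One of them contains a set $E''\subset E'$ with $\Hd(E'')\ge cmr_*^n$. Fix $x_0\in E''$ and put $\Psi=\Psi_{x_0,r_*}$. Then
\[
\Psi^{-1}(E'')\subset Q_0,\qquad\Hd(\Psi^{-1}(E''))\ge cm^{n/d}.
\]
The quantity $\omega(y,r)$ for the equation of $u\circ\Psi$ is at most $C\omega(\Psi(y),Cr_*r)$. So, by \eqref{affine} and \eqref{morrey}, the function $u\circ\Psi$ and the set $\Psi^{-1}(E'')$ satisfy the hypotheses of Proposition \ref{p:local} when $c_*$ is small enough.

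Let $x\in E$ be the image under $\Psi$ of the point given by that proposition. Put
\[
\cE_k=x+r_*g(x_0)^{1/2}B_{A^{-k}},\qquad\cN_k=1+\log\frac{\|U\|_{L^2(\cE_k)}}{\|U\|_{L^2(\cE_{k+1})}}.
\]
The ellipsoid $\cE_k$ lies between the balls with center $x$ and radii $\lambda^{\pm1/2}r_*A^{-k}$. The number $\cN_k$ is comparable to $\max\{1,N_k(\Psi^{-1}x)\}$, where the index is that of $u\circ\Psi$. Thus $x$ is a Lebesgue point of $U$ and, for some $1\le K\le C\log(2/m)$,
\begin{equation}\label{key}
\|U\|_{L^2(\cE_0)}\le|U(x)|\exp\big(CK\max_{k\le K}\cN_k\big),\qquad\cN_k\le Ce^k\cN_0 .
\end{equation}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
We may assume that $m\le1$ and $\|U\|_{L^2(\Omega)}=1$. Let $t=\|U\|_{L^2(\cE_1)}\in(0,1]$. Then $\cN_0\le\log(e/t)$, and \eqref{key} gives
\[
t\le(e/t)^{C_m}\sup_E|U|,
\]
where $C_m$ depends on $m$ but not on $u$ or $E$. Hence $t\le e(\sup_E|U|)^{1/(1+C_m)}$. The set $\cE_1$ contains the ball with center $x\in\Omega(\rho)$ and radius $\sqrt\lambda\,r_*/A$, so both inequalities follow from Corollary \ref{c:chain}.

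To get \eqref{holder}, take $d=n$ and replace $E$ by the set of its points that are Lebesgue points of $u$ with $|u|\le\epsilon\sqrt{2/m}$. By Chebyshev's inequality this set has measure at least $m/2$.
\end{proof}

\begin{remark}
The lower order terms enter the constants only through a majorant, tending to zero with $r$, of $\sup_x\mu(B_r(x)\cap\Omega)$. For $V\in L^{s/2}$ and $W_1,W_2\in L^s$, $s>n$, the norms of the coefficients provide such a majorant. The critical norms alone do not suffice. Indeed, the function $u_0=x_1x_2(1+|x|^2)^{-(n+2)/2}$ belongs to $L^2(\R^n)$ and solves
\[
\Delta u_0=-(n+2)(n+4)(1+|x|^2)^{-2}u_0.
\]
The functions $t^{n/2}u_0(tx)$ have the same $L^2$ norm, and their potentials have the same $L^{n/2}$ norm. As $t\to\infty$, they concentrate at the origin and tend to zero uniformly away from it.
\end{remark}

\section{On the Remez inequality}
For first order terms in $L^s$, $s>n$, Theorem III removes the factor $e^k$ in \eqref{key}. This leads to Theorem \ref{th3}.

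\begin{proof}[Proof of Theorem \ref{th3}]
Decreasing $\rho$ does not increase $\cN$. So we may assume that $\rho<\rho_0$ and that \eqref{cacc} holds in all balls of radius at most $\rho$ contained in $\Omega$. Let $\|U\|_{L^2(\Omega)}=1$ and $r_1=\kappa_0\rho/2$. Corollary \ref{c:chain}, with $\rho/2$ in place of $\rho$, gives
\begin{equation}\label{lower}
\|U\|_{L^2(B_{r_1}(y))}\ge e^{-C\cN},\qquad y\in\Omega(\rho/2).
\end{equation}
We claim that
\begin{equation}\label{doubling}
\|U\|_{L^2(B_{2r}(x))}\le e^{C\cN}\|U\|_{L^2(B_r(x))},\qquad x\in\Omega(\rho),\quad r<r_1.
\end{equation}
In case (a) this follows at once from Theorem III and \eqref{lower}.

In case (b) let $v=u-c$, where $c$ is the mean of $u$ over $B_r(x)$. For $y\in\Omega(\rho/2)$, inequalities \eqref{lower} and \eqref{cacc} give $\|v\|_{L^2(B_{2\kappa_0\rho}(y))}\ge e^{-C\cN}$. By the Poincar\'e inequality,
\[
\|v\|_{L^2(B_\rho(y))}\le C\|v\|_{L^2(B_{2\kappa_0\rho}(y))}+C\le e^{C\cN}\|v\|_{L^2(B_{2\kappa_0\rho}(y))}.
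\]
Now we use \eqref{cacc}, apply Theorem III twice to $v$, and use the Poincar\'e inequality again:
\begin{align*}
\|\nabla u\|_{L^2(B_{2r}(x))}&\le Cr^{-1}\|v\|_{L^2(B_{4r}(x))}\\
&\le e^{C\cN}r^{-1}\|v\|_{L^2(B_r(x))}\le e^{C\cN}\|\nabla u\|_{L^2(B_r(x))}.
\end{align*}
This proves \eqref{doubling}.

Choose $c_*$ in Section \ref{s:loc} so small that $\lambda^{-1/2}r_*<r_1$. By \eqref{doubling}, $\cN_k\le C\cN$ for all $k$. Applying \eqref{doubling} at most $C\log(2/m)$ times and using \eqref{lower}, we also get
\[
\|U\|_{L^2(\cE_0)}\ge(m/2)^{C\cN}.
\]
Since $K\le C\log(2/m)$, the first inequality in \eqref{key} gives $1\le(2/m)^{C\cN}|U(x)|$, as required.
\end{proof}

\end{document}
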